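# The price of computation in linear inverse problems over Besov classes

Claude

*Autonomous unpublished manuscript*

**Abstract:** We ask whether a function in a Besov ball can be recovered in polynomial time, at nearly the minimax risk $R$, from a noisy image under an arbitrary known linear operator. For the balls of $B^s_{1,r}$ and the $\mathbb L_2$ loss we give an algorithm which builds a frame from the operator and has risk $R^{1-1/(4s)}$, up to logarithmic factors, for every operator. We prove that no polynomial-time algorithm achieves a larger exponent unless the planted clique conjecture is false. The exponent is $3/4$ for functions of bounded variation, and $1/2$ for linear regression over an $\ell_1$ ball.

We then treat all balls $B^s_{\pi,r}$ and all $\mathbb L_p$ losses. Under the bipartite form of the same conjecture, the minimax risk can be reached up to logarithms, in polynomial time and for all operators, if and only if $p\le2\le\pi$ or $p=\infty$. In every other case the loss is polynomial.

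## 1. Introduction

Suppose that a function $f$ is to be estimated from $Y=Kf+\varepsilon\dot W$, where $K$ is a known linear operator and $\dot W$ is a white noise. When the regularity of $f$ is inhomogeneous, the successful methods threshold the data in a system which suits both the operator and the function. Examples are the vaguelettes of Donoho [9] and the needlets of Kerkyacharian, Petrushev, Picard and Willer [16]. These methods are fast, and minimax up to logarithmic factors over Besov balls. Each of them assumes some compatibility between $K$ and a multiscale system.

It is natural to ask whether this assumption can be removed. Given any $K$, can one compute a suitable system, or any other estimator, which is nearly minimax? We answer this question for the whole Besov scale and all $\mathbb L_p$ losses. Write $R$ for the minimax risk.

- For $B^s_{1,r}$ and the $\mathbb L_2$ loss, a polynomial-time algorithm has risk $R^{1-1/(4s)}$ for every operator (Theorem 1).
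- This exponent cannot be increased (Theorem 2). There is even a single compact operator on which all polynomial-time algorithms fail to increase it (Corollary 1).
- The exponent $1$ is achievable for all operators exactly when $p\le2\le\pi$ or $p=\infty$ (Theorem 3).

The upper bounds are unconditional. The lower bounds are reductions from the planted clique problem (Theorem 2) and from its bipartite version (Theorem 3).

The two regions in Theorem 3 are those where linear estimators were already known to be nearly minimax for all operators. Outside them, the good properties of wavelet and needlet algorithms cannot be extended to general operators. To our knowledge, this is the first proof of a gap between the minimax risk and the polynomial-time risk over $\ell_1$ balls or convex Besov balls.

Section 2 describes the model, the earlier work and the two conjectures. Section 3 constructs the frame and the algorithm. Sections 4 and 5 state the results, and sections 6 and 7 prove them. The appendix contains three auxiliary lemmas.

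## 2. Inverse models

### 2.1. Besov balls and minimax risk

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|_q$ for the $\ell_q$ norm and $\|\cdot\|_F$ for the Frobenius norm. Let $(\psi_{jk})$ be the periodized Meyer wavelets on $[0,1]$, and consider
$$f=\sum_{j=0}^J\sum_{k=1}^{2^j}\beta_{jk}\psi_{jk},\qquad \beta\in\mathbb R^n,\quad n=2^{J+1}-1 .$$
With $\beta_j=(\beta_{jk})_k$ and $1\le p\le\infty$, one has (see [19])
$$c\max_j2^{j(\frac12-\frac1p)}\|\beta_j\|_p\le\|f\|_{\mathbb L_p}\le C\sum_j2^{j(\frac12-\frac1p)}\|\beta_j\|_p. \tag{1}$$
By sufficiency, the white noise model reduces to
$$Y=K\beta+\varepsilon\xi,\qquad \xi\sim N(0,I_n), \tag{2}$$
where $K$ is an arbitrary $n\times n$ matrix. For $1\le\pi,r\le\infty$, the unit ball of $B^s_{\pi,r}$ is
$$\mathcal B=\big\{\beta:\ \big\|(\|\beta_j\|_\pi/\rho_j)_j\big\|_r\le1\big\},\qquad \rho_j=2^{-j(s+\frac12-\frac1\pi)} .$$
The risk of an estimator is $\sup_{\beta\in\mathcal B}(\mathbb E\|\hat f-f\|_{\mathbb L_p}^2)^{1/2}$. Its infimum over all estimators is $R=R(K,\varepsilon)$.

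Throughout, $a\lesssim b$ means $a\le C(\log 2n)^Cb$, where $C$ depends only on the fixed parameters. The notation $a\asymp b$ refers to constant factors.

### 2.2. Polynomial-time algorithms

The parameters $s,\pi,r,p$ are fixed, and rational or infinite. An algorithm receives $K$ and $\varepsilon$ with rational entries, and reads digits of $Y$. It may be randomized, and it must run in time polynomial in the length of its input. Convex programs are solved, and continuous variables are sampled, with exponentially small errors. These errors affect none of the bounds below, and we do not display them.

**Definition 1.** *An exponent $\theta\in(0,1]$ is attainable if some polynomial-time algorithm has risk $\lesssim R(K,\varepsilon)^\theta$ for all $J$, $K$ and $\varepsilon$.*

Thus $\theta=1$ means minimax up to logarithmic factors.

### 2.3. Earlier methods

The wavelet-vaguelette, wavelet-Galerkin and needlet methods [9, 7, 16] treat structured operators. For arbitrary operators, Donoho [8] showed that linear functionals over convex classes can be estimated nearly optimally by convex programming. This settles the loss $\mathbb L_\infty$. Juditsky and Nemirovski [12] proved that computable linear estimators are nearly minimax on ellitopes, which settles $p\le2\le\pi$.

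To go beyond these cases they introduced polyhedral estimates [13], and studied their design for polytopes and sparse signals [14, 15]. These estimates come with computable risk bounds, but their optimality is known only under further assumptions. Zhang [22] obtained a nearly minimax algorithm over $\ell_1$ balls for every design, when the target is $K\beta$ rather than $\beta$. Neykov [20] gives fast nearly minimax estimators for balls of symmetric norms.

Computational lower bounds are known for nonconvex classes: sparse principal components [3], sparse submatrices [18] and exactly sparse regression [23]. In our problem the class is convex, and without noise any feasible point is minimax within a factor $2$.

### 2.4. Planted cliques

We say that two sequences of distributions are *indistinguishable* if, for every randomized polynomial-time test, the difference of the two acceptance probabilities tends to zero.

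**Conjecture A** (planted clique; see [11, 2, 5]). *Let $0<\eta<1/2$. The random graph $G(v,1/2)$ is indistinguishable from the same graph with a clique added on a uniformly random set of $\lfloor v^{1/2-\eta}\rfloor$ vertices.*

**Conjecture B** (bipartite planted clique [4]). *Let $0<\eta<1/2$, $\gamma\ge1$ and $\nu=\lfloor m^\gamma\rfloor$. An $m\times\nu$ matrix of independent uniform signs is indistinguishable from the same matrix with a uniformly random $\lfloor m^{1/2-\eta}\rfloor\times\lfloor\nu^{1/2-\eta}\rfloor$ submatrix set to $+1$.*

## 3. General scheme for construction of a frame from the operator

In this section we observe
$$Y=Ax+\xi,\qquad x\in\mathbb R^n,\quad \|x\|_1\le1,$$
with standard Gaussian noise. We estimate $Tx\in\mathbb R^N$ in Euclidean norm, where $A$ and $T$ are arbitrary matrices. Let $R_T$ be the minimax root mean square error.

### 3.1. Linear inversion

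For a matrix $H$, the linear estimate $HY$ leaves the residual $\Lambda x$, where $\Lambda=T-HA$. The columns $\lambda_1,\dots,\lambda_n$ of $\Lambda$ will be our frame. The residual lies in the convex hull of the $\pm\lambda_i$, so we want these vectors to be short. Let $H_*$ minimize
$$\|H\|_F^2+\frac1N\max_i|\lambda_i|^2 . \tag{3}$$

### 3.2. Estimation of the frame coefficients

For $v\in\mathbb R^N$ put
$$\omega(v)=\min_h\big\{\|T^\top v-A^\top h\|_\infty+|h|\big\}. \tag{4}$$
Let $h_i$ be a minimizer for $v=\lambda_i$. It plays the role of a vaguelette. We estimate $\langle\lambda_i,\Lambda x\rangle$ by
$$Z_i=\langle h_i,Y\rangle-\langle\lambda_i,HY\rangle,$$
and we set
$$\hat t_H=HY+\Lambda\hat x,\qquad \hat x\in\operatorname*{argmin}_{\|u\|_1\le1}\|Z-\Lambda^\top\Lambda u\|_\infty .$$

### 3.3. The algorithm

Define the computable quantities
$$\Delta(H)=\max_i\big\{\omega(\lambda_i)+|H^\top\lambda_i|\big\},\qquad \mathfrak b(H)=2\|H\|_F^2+8\sqrt{2\log 2n}\;\Delta(H).$$
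The algorithm chooses $H\in\{0,H_*\}$ with the smaller value of $\mathfrak b(H)$, and returns $\hat t=\hat t_H$. It solves only linear and second order cone programs of polynomial size.

**Proposition 1.** *Let $\rho$ be the largest Euclidean norm of a column of $T$. Then*
$$\sup_{\|x\|_1\le1}\mathbb E|\hat t-Tx|^2\le C\sqrt{\log 2n}\ \min\big\{\sqrt N\,R_T^2,\ \rho R_T\big\}.$$

In particular the risk is within a factor $C(N\log2n)^{1/4}$ of the minimax risk.

The program (4) is that of Donoho [8], and the last step is a Dantzig selector, or polyhedral estimate [6, 13]. Following a linear step by a constrained fit is an idea of Zhang [22]. The use of the columns of a matrix as test directions also occurs in approximation algorithms for $2\to q$ norms [10]. What is new here is the choice (3) and its comparison with the minimax risk.

## 4. The $\ell_1$ scenario

In this section $\pi=1$, $p=2$ and $1\le r\le\infty$.

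**Theorem 1.** *Let $s\ge1/2$. The exponent*
$$\theta_*=1-\frac1{4s}$$
*is attainable.*

**Theorem 2.** *Let $s\ge1/2$ and assume Conjecture A. No exponent larger than $\theta_*$ is attainable.*

The obstruction can be placed in one operator, acting on the closed span of all the $\psi_{jk}$. In the next statement, an algorithm reads polynomially many (in $1/\varepsilon$) leading rows and columns of $K$, together with the corresponding data. It runs in time polynomial in $1/\varepsilon$.

**Corollary 1.** *Let $s>1/2$ and $\theta>\theta_*$, and assume Conjecture A. There is a compact injective operator $K$ for which no algorithm has risk $O(R(K,\varepsilon)^\theta)$ as $\varepsilon\to0$.*

*Remarks:*

1. The space of functions of bounded variation lies between $B^1_{1,1}$ and $B^1_{1,\infty}$. Its exponent is therefore $3/4$. Estimating each wavelet coefficient optimally and then using the constraint gives the guarantee $2s/(2s+1)$, which is $2/3$ in this case.
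2. For $s=1/2$ and $r=1$, $\mathcal B$ is the unit $\ell_1$ ball and (2) is linear regression with an arbitrary design. The best polynomial-time guarantee for $|\hat\beta-\beta|$ is then the square root of the minimax risk. For $|K\hat\beta-K\beta|$ there is no such gap [22].
3. The proof of Theorem 2 also shows that the factor $N^{1/4}$ in Proposition 1 cannot be replaced by $N^{1/4-\delta}$, even when $A$ is a multiple of the identity.
4. For $s>1/2$, Theorem 1 extends to every operator of norm at most $1$ on the infinite dimensional space. Take $n$ to be a power of $1/\varepsilon$ such that the discarded part of $f$ has norm at most $\varepsilon^3$. This changes the law of the data by $O(\varepsilon^2)$ in total variation. The estimator can be kept bounded and $R\ge c\varepsilon$, so the bound is unchanged. ◇

## 5. General Besov balls and $\mathbb L_p$ losses

**Theorem 3.** *Let $1\le\pi,r,p\le\infty$ and $s>(\frac1\pi-\frac1p)_+$.*

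(i) *If $p\le2\le\pi$ or $p=\infty$, the exponent $1$ is attainable.*

(ii) *In all other cases, under Conjecture B, there is $\theta_0<1$ such that no exponent larger than $\theta_0$ is attainable.*

*Remarks:*

1. Part (i) follows from [8, 12]. Part (ii) is new.
2. The operators used in Theorem 2 and in (ii) are invertible. They have $\|K\|\le1$, and $\|K^{-1}\|$ and $1/\varepsilon$ are polynomial in $n$.
3. For these operators a small system of test vectors does yield a much better estimator (Lemma 5). The difficulty is to find that system. We do not know whether a polynomial gap remains if unlimited time may be spent on $K$ before the data arrive. We also do not know the exact exponent in case (ii) when $(\pi,p)\ne(1,2)$. ◇

## 6. Proof of Theorem 1

We begin with a form of Assouad's lemma. It holds for any parameter set.

**Lemma 1.** *Suppose that all the sums $\sum_i\pm v_i$ belong to the parameter set, that $|Av_i|\le1$, and that the $Tv_i$ are mutually orthogonal. Then $\sum_i|Tv_i|^2\le7R_T^2$.*

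*Proof.* Take $x=\sum_i\sigma_iv_i$ with independent uniform signs. Given an estimator $\hat t$, let $\hat\sigma_i$ be the sign of $\langle\hat t,Tv_i\rangle$. By orthogonality,
$$|\hat t-Tx|^2\ge\sum_i|Tv_i|^2\,I\{\hat\sigma_i\ne\sigma_i\}.$$
Given the other signs, $\hat\sigma_i$ is a test between two standard Gaussian laws whose means are at distance at most $2$. Its error probability is at least $\Phi(-1)>1/7$. □

Write $\|\cdot\|_\infty$ in (4) as a maximum over the $\ell_1$ ball, and exchange minimum and maximum. Lemma 1, applied to one vector, gives
$$\omega(v)=\max\{\langle v,Tx\rangle:\ \|x\|_1\le1,\ |Ax|\le1\}\le\sqrt7\,R_T|v| . \tag{5}$$

**Lemma 2.** *The minimum of (3) is at most $7R_T^2$.*

*Proof.* Let $w$ range over the probability vectors in $\mathbb R^n$, and put $W=\operatorname{diag}(w)$. By the minimax theorem, the minimum of (3) equals
$$\max_w\min_H\Big\{\|H\|_F^2+\frac1N\|(T-HA)W^{1/2}\|_F^2\Big\}.$$
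Fix $w$, and set
$$T_w=TW^{1/2},\qquad A_w=AW^{1/2},\qquad \Sigma=(NI+A_w^\top A_w)^{-1}.$$
The inner minimum is a ridge regression, and its value is $\|T_w\Sigma^{1/2}\|_F^2$.

Let $u_1,\dots,u_{N'}$ be orthonormal right singular vectors of $T_w\Sigma^{1/2}$ for the nonzero singular values, so that $N'\le N$. Put $v_i=W^{1/2}\Sigma^{1/2}u_i$. The vectors $Tv_i$ are orthogonal, and $\sum_i|Tv_i|^2=\|T_w\Sigma^{1/2}\|_F^2$. We have $|Av_i|\le1$ because $\|A_w\Sigma^{1/2}\|\le1$. Finally, by the Cauchy–Schwarz inequality and $\|\Sigma\|\le1/N$,
$$\Big\|\sum_i\pm v_i\Big\|_1\le\Big|\Sigma^{1/2}\sum_i\pm u_i\Big|\le\sqrt{N'/N}\le1 .$$
Lemma 1 applies. □

**Proof of Proposition 1.** For any $H$,
$$Z_i-\langle\lambda_i,\Lambda x\rangle=\langle A^\top h_i-T^\top\lambda_i,x\rangle+\langle h_i-H^\top\lambda_i,\xi\rangle .$$
This variable is Gaussian. The absolute value of its mean and its standard deviation add up to at most $\Delta(H)$. Hence
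$$\mathbb E\|Z-\Lambda^\top\Lambda x\|_\infty\le\sqrt{2\log2n}\,\Delta(H).$$
By the definition of $\hat x$,
$$|\Lambda(\hat x-x)|^2\le\|\hat x-x\|_1\,\|\Lambda^\top\Lambda(\hat x-x)\|_\infty\le4\|Z-\Lambda^\top\Lambda x\|_\infty .$$
Since $\hat t_H-Tx=H\xi+\Lambda(\hat x-x)$, we obtain $\mathbb E|\hat t_H-Tx|^2\le\mathfrak b(H)$.

For $H=0$, (5) gives $\Delta(0)\le\sqrt7\rho R_T$. For $H_*$, Lemma 2 gives $\|H_*\|_F\le\sqrt7R_T$ and $|\lambda_i|\le\sqrt{7N}R_T$. Together with (5), this yields $\Delta(H_*)\le14\sqrt NR_T^2$. □

**End of the proof of Theorem 1.** Let first $r=1$. The vector $x=(\beta_{jk}/\rho_j)$ ranges over the unit $\ell_1$ ball. Apply Proposition 1 to each target $Tx=\beta_j$. Here $N=2^j$, $\rho=2^{-j(s-1/2)}$ and $R_T\le R$. Bounding the minimum by a geometric mean with weights $1-\frac1{2s}$ and $\frac1{2s}$, we get
$$\mathbb E|\hat\beta_j-\beta_j|^2\lesssim R\min\{2^{j/2}R,\ 2^{-j(s-1/2)}\}\le R^{2-\frac1{2s}} .$$
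It remains to sum over the $J+1$ levels.

If $r>1$, then $\beta/(J+1)$ belongs to the ball with $r=1$, whose minimax risk is at most $R$. Divide $Y$ by $J+1$ and add independent noise to restore the level $\varepsilon$. Then apply the previous algorithm and multiply its output by $J+1$. □

## 7. Proof of Theorems 2 and 3

We split a graph with a planted clique into two parts. The first part defines the operator, and the second simulates the data. An estimator which knows the clique has small risk, so $R$ is small. An algorithm with comparable risk then reveals the clique.

Throughout, $0<\eta<1/10$, $m\to\infty$, and $n$ is polynomial in $m$.

### 7.1. Planted configurations

A *configuration* with parameters $(m,\nu,k_1,k_2)$ is an $m\times\nu$ matrix
$$B=\tilde B+\mathbf 1_I\mathbf 1_S^\top,\qquad |I|=(1+o(1))k_1,\quad |S|=(1+o(1))k_2,$$
where $\tilde B$ has entries in $\{0,\pm1\}$ and
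$$|\tilde Bx|\lesssim\sqrt{m+t}\,|x|\quad\text{for all $t$ and all $x$ with at most $t$ nonzero entries.} \tag{6}$$
A *hint* for a set is a sign vector which equals $+1$ on that set and has independent uniform entries elsewhere. Given the planted sets, it must be independent of $B$.

**Lemma 3.** *The following hold with probability $1-o(1)$.*

(a) *From the planted graph of Conjecture A, with $v=3m$ vertices and clique size $k$, one can compute a configuration with $\nu=m^2$, $k_1=k/3$ and $k_2=k^2/9$, together with a hint for $S$.*

(b) *From the planted matrix of Conjecture B, with planted size $k_1\times k_2$, one can compute a list of polynomial length which contains a configuration together with a hint for $S$. The same holds with a hint for $I$.*

*Proof.* (a) Split the vertices into three fixed parts $V_0,V_1,V_2$ of size $m$. Let $S_0,S_1,S_2$ be the traces of the clique on them. With probability $1-o(1)$ they all have size $(1+o(1))k/3$. We condition on them.

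Encode adjacency by signs. For $i\in V_0$, let $a_i$ and $a_i'$ be the adjacency vectors of $i$ towards $V_1$ and $V_2$. Let the $i$th row of $B$ be $a_i\otimes a_i'$, and put $I=S_0$ and $S=S_1\times S_2$. The block $V_1\times V_2$ of the adjacency matrix is a hint for $S$.

The rows of $\tilde B$ are independent. For $i\notin I$, the second moment matrix of the row is the identity. For $i\in I$, write $a_i=\mathbf 1_{S_1}+\tilde a_i$ and $a_i'=\mathbf 1_{S_2}+\tilde a_i'$. The row of $\tilde B$ is then
$$\mathbf 1_{S_1}\otimes\tilde a_i'+\tilde a_i\otimes\mathbf 1_{S_2}+\tilde a_i\otimes\tilde a_i' .$$
These three terms are uncorrelated and have disjoint supports. So the second moment matrix of this row has norm at most $k$. Hence $\mathbb E|\tilde Bx|^2\le(m+k^2)|x|^2\le4m|x|^2$, and Lemma 6 in the appendix gives (6).

(b) For each row, take this row as the hint and replace it by zeros to form $B$. When the row is the first planted one, it is a hint for the set $S$ of planted columns. The set $I$ consists of the other planted rows. The entries of $\tilde B$ are independent and centered, so Lemma 6 gives (6). For a hint for $I$, remove a column instead. □

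**Lemma 4.** *Suppose that a polynomial-time procedure, run on the planted input, outputs a list of sets. Suppose that with probability bounded away from zero, along an infinite sequence of sizes, the list contains a set $U$ with $|U\triangle I|=o(|I|)$. Then the corresponding conjecture is false. In case (b) the same holds with $S$ in place of $I$.*

*Proof.* Use the block $V_0\times V_1$ in case (a), and the whole matrix in case (b). For each $U$ in the list, let $U'$ be the set of indices on the other side whose entries over $U$ have sum at least $|U|/2$. Accept if $|U|,|U'|\ge m^{1/4}$ for some $U$.

A set $U$ as in the statement is accepted, because $U'$ then contains all the planted indices of the other side. Now suppose that nothing is planted. A fixed $u\times u'$ submatrix has mean at least $1/2$ with probability at most $e^{-uu'/8}$, and there are at most $m^{C(u+u')}$ such submatrices. So, with probability $1-o(1)$, none exists with $u,u'\ge m^{1/4}$. □

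### 7.2. Estimators which know the planted sets

Put $\mu=1/\lceil\log m\rceil$, and suppose that we observe $Y'=\mu x+\xi'$ with standard Gaussian noise. In both cases of Lemma 3 we have $k_1\le\sqrt m$ and $k_2\le\nu$.

**Lemma 5.** *Fix a configuration, and let $x$ range over a compact set $\mathcal X$.*

(a) *Let $1\le\pi<2$ and $\mathcal X\subset\mathbb R^\nu$, with $\|x\|_\pi\lesssim k_2^{1/\pi}$ on $\mathcal X$. Put*
$$D_1=\sqrt{mk_2}+k_2^{1/\pi}\nu^{1-1/\pi}.$$
*There is an estimator $\hat x\in\mathcal X$ with $\mathbb E|B(\hat x-x)|^2\lesssim D_1^2$ and $\mathbb E|\hat x-x|^2\lesssim k_2$. Moreover $|\tilde B\mathbf 1_S|\lesssim D_1$.*

(b) *Let $2<p<\infty$ and $\mathcal X\subset\mathbb R^m$, with $|x|\lesssim\sqrt{k_1}$ on $\mathcal X$. Put*
$$D_2=k_1^{1/p}\sqrt m+\nu^{1/p}\sqrt{k_1}.$$
*There is an estimator $\hat x\in\mathcal X$ with $\mathbb E\|B^\top(\hat x-x)\|_p^2\lesssim D_2^2$. Moreover $\|\tilde B^\top\mathbf 1_I\|_p\lesssim D_2$.*

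*Proof.* Given polynomially many vectors $h$ of norm at most $1$, let $\hat x$ minimize $\max_h|\langle h,Y'-\mu u\rangle|$ over $u\in\mathcal X$. Then $e=\hat x-x$ satisfies
$$\max_h|\langle h,e\rangle|\le\zeta:=1+2\mu^{-1}\max_h|\langle h,\xi'\rangle|,\qquad \mathbb E\zeta^2\lesssim1 .$$

(a) Use the coordinate vectors and $\mathbf 1_S/\sqrt{|S|}$. The $t$th largest entry of $e$ in absolute value is
$$\lesssim\zeta\min\{1,(k_2/t)^{1/\pi}\}.$$
Cut $e$ into $O(\log\nu)$ blocks according to the dyadic rank $t$ of its entries. Each block has Euclidean norm $\lesssim\zeta\sqrt{k_2}$, which gives the bound on $|e|$. By (6), the image of a block under $\tilde B$ has norm
$$\lesssim\zeta\sqrt{(m+t)t}\,\min\{1,(k_2/t)^{1/\pi}\}\lesssim\zeta D_1 .$$
The rank one part of $B$ contributes $\sqrt{|I|}\,|\langle\mathbf 1_S,e\rangle|\le\zeta\sqrt{m|S|}$. The block argument also applies to the vector $\mathbf 1_S$.

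(b) Use the columns of $\tilde B$ divided by $\sqrt m$, and $\mathbf 1_I/\sqrt{|I|}$. Then $\|\tilde B^\top e\|_\infty\le\zeta\sqrt m$. By duality, (6) shows that any $t$ entries of $\tilde B^\top e$ have Euclidean norm $\lesssim\sqrt{(m+t)k_1}$. So the $t$th largest entry in absolute value is
$$\lesssim\zeta\min\{\sqrt m,\sqrt{mk_1/t}\}+\sqrt{k_1}.$$
Since $p>2$, summing the $p$th powers gives $\|\tilde B^\top e\|_p\lesssim\zeta D_2$. The rank one part contributes at most $|S|^{1/p}\zeta\sqrt{|I|}\lesssim\zeta D_2$. The same argument applies to $\mathbf 1_I$, because $\|\tilde B^\top\mathbf 1_I\|_\infty\le|I|\lesssim\sqrt m$. □

### 7.3. The operator

Choose an $N_1\times N_2$ matrix $G$, an orthogonal matrix $O$ of size $N_2$, and scalars $a,b>0$. Choose also levels $j_1<j_2=J$ with $2^{j_1}\ge N_1$ and $2^{j_2}\ge N_2$. We parametrize $\beta$ by $(x,y,z)$ as follows:

- the first $N_1$ coefficients at level $j_1$ are $ay$;
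- the first $N_2$ coefficients at level $j_2$ are $bOx$;
- the remaining coefficients form $z$.

With $L$ a large power of $n$, consider the observations
$$Y'=\mu x+\xi',\qquad Y''=L(y-Gx)+\xi'',\qquad Y'''=Lz+\xi''' . \tag{7}$$
After multiplication by a small $\varepsilon=n^{-C}$, this is model (2) with an invertible $K$ of norm at most $1$. We take $a$ and $b$ to be powers of $2$, so that $K$ is rational. The model has two useful properties.

*The minimax risk is governed by $x$.* Let $\hat x$ be an estimator with values in $\mathcal X=\{x:b\|Ox\|_\pi\le\rho_{j_2}\}$. Estimate $y$ by $G\hat x+Y''/L$, and $z$ by $Y'''/L$. With $e=\hat x-x$, (1) gives
$$R\lesssim\sup_{x\in\mathcal X}\Big[a2^{j_1(\frac12-\frac1p)}(\mathbb E\|Ge\|_p^2)^{1/2}+b2^{j_2(\frac12-\frac1p)}(\mathbb E\|Oe\|_p^2)^{1/2}\Big]+\frac{n^C}L . \tag{8}$$
We always choose $L$ so large that the last term is negligible.

*The planted signal can be simulated.* Let $x_0$ be the indicator vector of a set for which we have a hint. Consider the signal $(x_0,Gx_0,0)$. For this signal, $Y''$ and $Y'''$ are pure noise. Lemma 7 converts the hint into $Y'$, with an error $o(1)$ in total variation. We can therefore run any algorithm on this signal without knowing $x_0$. The signal belongs to $\mathcal B$, for every $r$, as soon as
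$$a\|Gx_0\|_\pi\le\rho_{j_1}/2,\qquad b\|Ox_0\|_\pi\le\rho_{j_2}/2 . \tag{9}$$

### 7.4. End of the proof of Theorem 2

Let $\theta>\theta_*$ be attainable. Choose $\eta$ so small that
$$(s-\eta)\theta>s-\tfrac14+\tfrac52\eta . \tag{10}$$
Take $m=2^j$ and the configuration of Lemma 3(a). Then $k_1\asymp m^{1/2-\eta}$ and $k_2\asymp m^{1-2\eta}$. With $\pi=1$,
$$D_1\asymp m^{1-\eta},\qquad F:=k_2\sqrt{k_1}\asymp m^{\frac54-\frac52\eta},$$
so $D_1/F$ is polynomially small.

In (7), take $G=B$, $O$ the identity, $j_1=j$, $j_2=2j$ and $x_0=\mathbf 1_S$. We have $\rho_{j_1}=m^{1/2-s}$ and $\rho_{j_2}=m^{1-2s}$. Choose $a\asymp m^{-1-s}$, and let $b$ be the largest power of $2$ not exceeding $\rho_{j_2}/(4k_2)$. Since
$$\|B\mathbf 1_S\|_1\le|I||S|+\sqrt m\,|\tilde B\mathbf 1_S|\lesssim m^{3/2-\eta},$$
condition (9) holds for large $m$.

On $\mathcal X$ we have $\|x\|_1\le8k_2$. By (8), Lemma 5(a) and $s\ge1/2$,
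$$R\lesssim aD_1+b\sqrt{k_2}\lesssim m^{-s-\eta}+m^{\frac12-2s+\eta}\lesssim m^{-s+\eta}. \tag{11}$$

Run the algorithm on the simulated data, and read $\hat y$ from its output. On the true data, the root mean square of $a|\hat y-B\mathbf 1_S|$ is $\lesssim m^{-(s-\eta)\theta}$. By (10), this is polynomially smaller than $aF\asymp m^{-s+1/4-5\eta/2}$. Also $B\mathbf 1_S=|S|\mathbf 1_I+\tilde B\mathbf 1_S$, and $|\tilde B\mathbf 1_S|=o(F)$. By Markov's inequality, with probability $1-o(1)$,
$$\big|\hat y-|S|\mathbf 1_I\big|=o(k_2\sqrt{k_1}).$$

Let $U=\{i:\hat y_i>k_2/2\}$. Each index in $U\triangle I$ contributes at least $k_2^2/9$ to the square of the left side. Thus $|U\triangle I|=o(k_1)$, and by Lemma 4 this contradicts Conjecture A. □

**Proof of Corollary 1.** Keep $\eta$ as in (10). Let $j$ run through a sequence $j^{(1)}\ge3$, $j^{(i+1)}=2^{j^{(i)}}$. For each such $j$, draw an independent planted graph with $m=2^j$. Let $A_j$ be the map
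$$(\beta_j,\beta_{2j})\mapsto(\mu x,\ L(y-Bx))$$
constructed above. It satisfies $\|A_j\|,\|A_j^{-1}\|\le m^c$. Put $\varepsilon_j=m^{-c'}$ with $c'>c$ large.

Let $K$ act as $\varepsilon_jA_j$ on each of these pairs of levels, and as multiplication by $2^{-l}$ on every other level $l$. This operator is compact and injective.

At the noise level $\varepsilon_j$, the other coordinates are easy to estimate.

- The earlier blocks can be inverted with error $\varepsilon_j(\log m)^{O(1)}$.
- The later blocks can be estimated by zero, with error $O(2^{-m(s-1/2)})$.
- The remaining levels can be inverted as long as $2^l\le\varepsilon_j^{-1/(s+1)}$, and estimated by zero beyond. The error is $O(\varepsilon_j^{(s-1/2)/(s+1)})$.

So, for large $c'$, (11) holds for $R(K,\varepsilon_j)$ with probability $1-o(1)$, the logarithms being those of $m$.

Fix an algorithm, and suppose that it has risk $O(R^\theta)$ with positive probability over $K$. At the level $\varepsilon_j$, for large $j$, it does not read the later blocks. Given a graph on $3m$ vertices, we use that graph for block $j$ and draw the earlier blocks ourselves. We then simulate the signal which is planted in block $j$ and zero elsewhere. As above, we recover $I$ up to $o(|I|)$ indices, with probability bounded away from zero. This contradicts Lemma 4 and Conjecture A.

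Hence each algorithm fails for almost every $K$. There are countably many algorithms, so some $K$ defeats them all. □

### 7.5. Proof of Theorem 3(i)

Let $p=\infty$. For each coefficient $\beta_{jk}$, solve (4) with $A=K/\varepsilon$, replacing $\|\cdot\|_\infty$ by the support function of $\mathcal B$. As in (5), this gives a linear estimator whose bias and standard deviation are at most $\sqrt7$ times the minimax risk for $\beta_{jk}$. By (1), that risk is at most $C2^{-j/2}R$. A Gaussian maximal inequality and (1) finish the proof. This is the argument of [8].

Let $p\le2\le\pi$. As in section 6, changing $r$ costs only a power of $J+1$, so we may take $r=\infty$. We use the following case of the near-optimality theorem of [12, Chapter 4]. Suppose that the parameter set and the unit ball of the dual of the loss norm both have the form $\{u:(u_i^2)_i\in\mathcal T\}$. Here $\mathcal T$ is a tractable, convex, compact and monotone subset of a positive orthant of dimension at most $n$. Then a linear estimator, computable by convex programming, has expected loss at most $C\log 2n$ times the minimax expected loss.

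The theorem applies to $\mathcal B$ and to each target $\beta_j$ with the $\ell_p$ loss, because $\pi$ and the exponent conjugate to $p$ are both at least $2$. The error of a linear estimator is Gaussian, so the first and second moments of its norm are equivalent. We conclude by (1). □

### 7.6. Proof of Theorem 3(ii)

We use the configurations of Lemma 3(b), with
$$\nu=\lfloor m^\gamma\rfloor,\qquad k_1=\lfloor m^{1/2-\eta}\rfloor,\qquad k_2=\lfloor\nu^{1/2-\eta}\rfloor,$$
and $m$ a power of $4$. The reduction is run on every member of the list, and we analyze the good one. There are two cases. In each, we define an error scale $D$ and a signal scale $F$.

**Case 1: $\pi<2$ and $p<\infty$.** Choose $\gamma>1$ with $\gamma(1-1/\pi)<1/2$. Let $D=D_1$ and $F=k_2\sqrt{k_1}$. At $\eta=0$, the exponents of $m$ in the two terms of $D$ are
$$\frac12+\frac\gamma4\quad\text{and}\quad\gamma\Big(1-\frac1{2\pi}\Big).$$
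Both are smaller than the exponent $\frac\gamma2+\frac14$ of $F$.

Take $G=QB$, where $Q$ is the $M\times m$ matrix of Lemma 8. Let $O$ be the identity and $x_0=\mathbf 1_S$, and use a hint for $S$. Choose $b\asymp\rho_{j_2}k_2^{-1/\pi}$ so that the second inequality in (9) holds. Then Lemma 5(a) applies to $\mathcal X$. Put $\alpha=a2^{j_1(1/2-1/p)}M^{1/p}$.

**Case 2: $\pi\ge2$ and $2<p<\infty$.** Choose $1<\gamma<p/2$. Let $D=D_2$ and $F=k_1k_2^{1/p}$. At $\eta=0$, the exponents in $D$ are
$$\frac12+\frac1{2p}\quad\text{and}\quad\frac\gamma p+\frac14 .$$
Both are smaller than the exponent $\frac12+\frac\gamma{2p}$ of $F$.

Take $G=B^\top$ and $x_0=\mathbf 1_I$, and use a hint for $I$. Let $O$ be the normalized Hadamard matrix with its columns multiplied by independent random signs. By Hoeffding's inequality, with probability $1-o(1)$,
$$\|Ox_0\|_\infty\le\sqrt{k_1/m}\,\log m .$$
Choose
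$$b\asymp\frac{\rho_{j_2}}{m^{1/\pi}\sqrt{k_1/m}\,\log m}$$
so that the second inequality in (9) holds. Since $\pi\ge2$, every $x\in\mathcal X$ satisfies $|x|\le m^{1/2-1/\pi}\|Ox\|_\pi\lesssim\sqrt{k_1}$. So Lemma 5(b) applies. Put $\alpha=a2^{j_1(1/2-1/p)}$.

**Conclusion in both cases.** By continuity, we can fix $\eta>0$ and $g>0$ such that $F/D\ge m^g$ for large $m$. Let $j_1$ be the least level with $2^{j_1}\ge N_1$. Take $a$ polynomially small in $m$, so that the first inequality in (9) holds. Then $\alpha D\ge m^{-c}$ for a constant $c>g$ which does not depend on $j_2$.

Both $x$ and $\hat x$ lie in $\mathcal X$. The second term of (8) is therefore at most $2N_22^{-j_2(s-1/\pi+1/p)}$. Since $s>1/\pi-1/p$, we can make it smaller than $m^{-c}$ by taking $j_2$ to be a large multiple of $\log m$. Then (8), Lemma 5 and, in Case 1, Lemma 8 give
$$R\lesssim\alpha D .$$

Put $\theta_0=1-g/c$, and suppose that some $\theta>\theta_0$ is attainable. The corresponding algorithm has risk
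$$\lesssim(\alpha D)^\theta\le\alpha D\,m^{c(1-\theta)},$$
which is polynomially smaller than $\alpha F$. Run it on the simulated data, and read $\hat y$ from its output. By (1) and Markov's inequality, the following statements hold with probability $1-o(1)$.

In Case 1, $M^{-1/p}\|\hat y-QB\mathbf 1_S\|_p=o(F)$. Compute a minimizer $\hat v$ of $\|\hat y-Qv\|_p$. By Lemmas 8 and 5(a),
$$\big|\hat v-|S|\mathbf 1_I\big|=o(k_2\sqrt{k_1}).$$
Thresholding $\hat v$ at $k_2/2$ recovers $I$ up to $o(k_1)$ indices.

In Case 2, Lemma 5(b) gives
$$\big\|\hat y-|I|\mathbf 1_S\big\|_p=o(k_1k_2^{1/p}).$$
Thresholding $\hat y$ at $k_1/2$ recovers $S$ up to $o(k_2)$ indices.

By Lemma 4, either conclusion contradicts Conjecture B. □

## 8. Appendix: Three auxiliary lemmas

### 8.1. Restricted norms

**Lemma 6.** *Let $\tilde B$ be an $m\times\nu$ matrix, $m\le\nu$, with independent rows and entries bounded by $1$. Suppose that $\mathbb E|\tilde Bx|^2\le4m|x|^2$ for all $x$. Then, with probability tending to $1$ as $\nu\to\infty$,*
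$$|\tilde Bx|\le C(\log\nu)^3\sqrt{m+t}\,|x|$$
*for all $t$ and all $x$ with at most $t$ nonzero entries.*

*Proof.* Let $b_{i,E}$ be the restriction of the $i$th row to a set $E$ of columns, and put
$$X_t=\max_{|E|\le t}\Big\|\sum_ib_{i,E}b_{i,E}^\top\Big\| .$$
We use the main lemma of Rudelson and Vershynin [21]. For fixed vectors with entries bounded by $1$, and independent signs $\sigma_i$, it gives
$$\mathbb E_\sigma\max_{|E|\le t}\Big\|\sum_i\sigma_ib_{i,E}b_{i,E}^\top\Big\|\le C\sqrt t\,(\log\nu)^2X_t^{1/2}.$$
By symmetrization and Jensen's inequality,
$$\mathbb EX_t\le4m+C\sqrt t\,(\log\nu)^2(\mathbb EX_t)^{1/2}.$$
Hence $\mathbb EX_t\le C(m+t\log^4\nu)$. Apply Markov's inequality, with the factor $\log^2\nu$, to each of the $O(\log\nu)$ dyadic values of $t$. □

### 8.2. From signs to Gaussian data

The next lemma is the rejection kernel of [5]; see also [18].

**Lemma 7.** *Let $\mu=1/\lceil\log m\rceil$. A hint for a set $U$, of length polynomial in $m$, can be converted in polynomial time into a vector whose law is within $o(1)$ of $N(\mu\mathbf 1_U,I)$ in total variation.*

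*Proof.* Let $\phi_\mu$ be the density of $N(\mu,1)$. Treat the coordinates independently. Replace $+1$ by a sample from $\phi_\mu$. Replace $-1$ by a sample from the density proportional to $(2\phi_0-\phi_\mu)_+$, obtained by rejection from $\phi_0$.

A planted coordinate then has the right law. For a uniform sign, the distance to $N(0,1)$ in total variation is at most
$$\int(\phi_\mu-2\phi_0)_+\le\mathbb P\{N(\mu^2/2,\mu^2)>\log2\}\le e^{-c/\mu^2}.$$
This is smaller than any negative power of $m$. □

### 8.3. Euclidean subspaces of $\ell_p$

**Lemma 8.** *Let $1\le p<\infty$. One can compute in polynomial time an $M\times m$ sign matrix $Q$, with $M\le m^{C}$ for large $m$, such that $M^{-1/p}\|Qv\|_p\asymp|v|$ for all $v$.*

*Proof.* Fix an even integer $\ell\ge\max\{p,4\}$. By [1], there is a matrix $Q$ of this size whose uniformly random row $q$ has $\ell$-wise independent uniform signs. The moments of $\langle q,v\rangle$ up to order $\ell$ are those of a Rademacher sum. Khintchine's inequality gives the upper bound. The second and fourth moments, with Hölder's inequality, give $\mathbb E|\langle q,v\rangle|\ge|v|/\sqrt3$, and hence the lower bound. □
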